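\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{teor}{Theorem}[section]
\newtheorem{cor}[teor]{Corollary}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lemma}[teor]{Lemma}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Chat{\widehat{\mathbb{C}}}
\def\eps{\epsilon}
\def\whrho{\widehat{\rho}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Crit}{\operatorname{Crit}}

\title{On ergodic components and conformal measures\\ of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that if no iterate of a rational map is close to the identity on a
disc centered on the Julia set, then Lebesgue measure has finitely many ergodic
components on the Julia set, and the conformal measures of each exponent span a
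space of bounded dimension. No condition is imposed on the critical orbits and no
puzzle is used. We also prove that the hypothesis can fail only if the map has
nearly indifferent cycles, or long arcs which are almost fixed by an iterate.
\end{abstract}

\section{Introduction}

Lomonaco, Petersen and Shen \cite{LPS}, extending a theorem of Ma\~n\'e \cite{M},
showed that a weak condition on the periodic orbits of a circle covering produces
a metric which the map expands. In this paper we prove a theorem of this kind for
rational maps of the sphere, with arbitrary recurrent critical points, and we
apply it to their measurable dynamics.

For smooth interval maps with non-flat critical points, Lebesgue measure has
finitely many ergodic components outside the basins of periodic attractors, by
work of Blokh and Lyubich \cite{BL} and of van Strien and Vargas \cite{vSV}.
Lyubich \cite{L2} asked whether a rational map of degree $d$ has at most $2d-2$
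ergodic components on its Julia set. The Julia set may be the whole sphere, or
nowhere dense and of positive area \cite{BC,AL}. The same finiteness question
makes sense for Sullivan's conformal measures \cite{S}, whatever the area.
The closest earlier results either require expansion along typical or critical
orbits \cite{DMNU,GS}, or rely on puzzles and renormalization, as do those of Prado
\cite{P} and of Clark, Drach, Kozlovski and van Strien \cite{CDKvS}.
No puzzle is known for a general rational map.

We obtain finiteness for all rational maps which are \emph{locally discrete}.
This means that no iterate is close to the identity on a disc centered on the
Julia set; the name is borrowed from groups of circle diffeomorphisms
\cite{DKN}. We then prove an analogue of the Margulis lemma, which reduces local
discreteness to a condition on multipliers and the absence of arcs like those in
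a Herman ring. This is not a complete answer to Lyubich's question.
Maps with parabolic or Cremer cycles, or with repelling multipliers accumulating
on the unit circle, are not locally discrete, and for them we only control the
orbits which avoid the centers of the offending discs. Moreover our bound depends
on the map, and we do not show that it is $2d-2$.

The main tool is a family of conformal metrics whose curvature is prescribed by
the measure of maximal entropy. They take the place of the successive depths of a
puzzle. The map expands each of them up to an error whose total mass is bounded by
the Gauss--Bonnet formula. The idea of bounding the failure of expansion in this
way is due to Ye \cite{Y}, who used hyperbolic metrics of punctured spheres to
exclude wandering domains (see also \cite{PRW}). The advantage of our metrics is
that they have no thin parts.

\section{Setting and statement of the results}

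Throughout, $f$ is a rational map of degree $d\ge2$, with Julia set $J$ and
critical set $\Crit$. Distances, discs $B(z,s)$, the area $dA$ and the derivative
$|Df|$ refer to the spherical metric $|d\zeta|/(1+|\zeta|^2)$. A \emph{chart at
$z$} is a stereographic coordinate obtained by rotating $z$ to $0$. If
$\rho$ is a conformal metric, $|Df|_\rho$ is the derivative measured in $\rho$.
Unless we say otherwise, $c$ and $C$ denote positive constants depending only
on $f$, which may change from line to line.

Let $\mu$ be the measure of maximal entropy \cite{FLM,L1}. It is a probability
measure with support $J$, it has continuous local potentials and hence no atoms,
and $f^*\mu=d\cdot\mu$. For $\tau\ge3$ define the \emph{scale function}
$$
r_\tau(z)=\sup\{s\le r_1:\ \tau\,\mu(B(z,s))\le1\},
$$
where $r_1<\frac12\diam J$ is a small constant, fixed in
Section~\ref{s:metrics}. The function $r_\tau$ is positive and $1$-Lipschitz, and
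it tends to $0$ uniformly on $J$ as $\tau\to\infty$. For $A\geq 1$ we use the critical
neighborhoods
$$
V_{\tau,A}=\bigcup_{\omega\in\Crit}
\bigl\{z:\ \dist(z,\omega)\le A\min(r_\tau(z),r_\tau(\omega))\bigr\}.
$$

For $\eta>0$ denote by $Z_\eta$ the set of $z\in J$ for which there exist
$0<s\le1/10$ and $q\ge1$ with
$$
\dist(f^q(w),w)\le\eta s\qquad\text{for all }w\in B(z,s).
$$
Denote by $J_\eta$ the set of points of $J$ whose orbit never meets $Z_\eta$.
We call $f$ \emph{locally discrete} if $Z_\eta=\emptyset$ for some $\eta>0$.
The first two theorems hold for every rational map.

\begin{teor}\label{t:koebe}
There are $\theta>0$ and continuous conformal metrics $\rho_\tau$, $\tau\ge3$,
such that for every $\eta>0$ there exists $A$ with the following property.
Let $\tau\ge3$, and let $z_0,\dots,z_n$ be an orbit in $J$ such that
$z_0,\dots,z_{n-1}$ lie outside $Z_\eta\cup V_{\tau,A}$. Then
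$|Df^n(z_0)|_{\rho_\tau}\ge1/2$, and the branch of $f^{-n}$ taking $z_n$ to $z_0$
extends to a univalent map
$$
B(z_n,\theta r_\tau(z_n))\longrightarrow B(z_0,r_\tau(z_0)/20).
$$
\end{teor}

The point is that $\theta$ and $A$ do not depend on $\tau$. So the first entry
maps to arbitrarily small critical neighborhoods have uniform Koebe space.

For $\delta>0$, a \emph{$\delta$-conformal measure} is a finite Borel measure $m$
on $J$ such that $m(f(E))=\int_E|Df|^\delta\,dm$ whenever $f$ is injective on the
Borel set $E$.

\begin{teor}\label{t:finite}
For every $\eta>0$ there exists $N$ such that, for every $\delta>0$, any family of
pairwise singular $\delta$-conformal measures giving positive mass to $J_\eta$
has at most $N$ members.
\end{teor}

An \emph{ergodic component} is a completely invariant set of positive area which
is not a disjoint union of two such sets. A \emph{physical measure} is a
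probability measure which is the limit of the time averages along a set of orbits
of positive area.

\begin{cor}\label{c:main}
Let $f$ be locally discrete. Then there exists $N$ such that:
\begin{enumerate}
\item[(a)] for every $\delta>0$, the $\delta$-conformal measures span a vector space
of dimension at most $N$;
\item[(b)] up to a set of zero area, $J$ is a union of at most $N$ ergodic
components;
\item[(c)] on each component, $\omega(x)$ is almost everywhere equal to one compact
set, and this set contains a critical point;
\item[(d)] $f$ has finitely many physical measures.
\end{enumerate}
\end{cor}

These results are proved in Section~\ref{s:entry}. In Section~\ref{s:margulis} we
show what is needed for local discreteness to fail.

\begin{teor}\label{t:margulis}
There is $\delta_0>0$ such that, if $f$ is not locally discrete, then for every
$\eps>0$ at least one of the following holds:
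\begin{enumerate}
\item[(1)] $f$ has a cycle whose multiplier satisfies $1-\eps<|\lambda|<1+\eps$;
\item[(2)] there are $q\ge1$ and an arc of diameter at least $\delta_0$ on which
$\dist(f^q(w),w)<\eps$.
\end{enumerate}
If $f$ is a polynomial, then (1) holds.
\end{teor}

We say that $f$ has \emph{almost fixed arcs} if (2) holds for every $\eps>0$.
A large invariant curve on which $f$ is conjugate to a rotation is the basic
example.

\begin{cor}
Suppose that the multipliers of the cycles of $f$ are bounded away from the unit
circle, and that $f$ has no almost fixed arcs or is a polynomial. Then all the
conclusions of Corollary~\ref{c:main} hold.
\end{cor}

\section{First entry maps to critical neighborhoods}\label{s:entry}

We begin by deducing the finiteness statements from Theorem~\ref{t:koebe}.
Conformal measures need not be doubling, so we use the differentiation theorem
which comes from Morse's covering theorem (\cite{Mo}, see also
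\cite[Chapter~I]{G}):

\medskip\noindent
(D) \emph{Let $m_1,m_2$ be mutually singular finite Borel measures on $\C$ and let
$K\ge1$. For $m_1$-almost every $x$, we have $m_1(U)>0$ and $m_2(U)/m_1(U)\to0$ as
$\diam U\to0$, where $U$ runs over the open convex sets which lie between two
discs centered at $x$ whose radii have ratio $K$.}
\medskip

\begin{proof}[Proof of Theorem~\ref{t:finite}]
Let $m_1,\dots,m_k$, $k\ge2$, be such a family. Rotate the sphere so that $\infty$
is not an atom of any $m_i$. Let $G$ be a branch of $f^{-n}$ on a small disc
$B(y,8s)$, with image in a small neighborhood of a point $x\in\C$, and suppose
$x\in G(B(y,s/2))$. Put $B=B(y,s)$. The radius of convexity of univalent functions
is $2-\sqrt3>1/8$, so by Koebe's theorem $U=G(B)$ is a set as in (D), with an
absolute constant $K$. Again by Koebe's theorem,
\begin{equation}\label{e:transfer}
\frac{m_j(B)}{m_i(B)}\le C^\delta\,\frac{m_j(U)}{m_i(U)}
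\qquad\text{if }m_i(U)>0.
\end{equation}
For each $i$ choose $x_i\in J_\eta$ at which (D) holds for all the pairs
$(m_i,m_j)$, $j\ne i$. Let $A$ be given by Theorem~\ref{t:koebe}.

We claim that the orbit of $x=x_i$ meets $V_{\tau,A}$, for every $\tau$. If not,
put $s=\theta\min r_\tau$. For all $n$ the branch $G_n$ taking $f^n(x)$ to $x$ is
univalent on $B(f^n(x),s)$. Its derivative at the center tends to $0$. Indeed,
otherwise infinitely many iterates would map a fixed neighborhood of $x$ into discs
of radius $s$, whereas all high iterates map it over $J$. By (D) and
\eqref{e:transfer}, $m_j(B(f^n(x),s/10))\to0$ for $j\ne i$. So $m_j$ vanishes on a
disc centered on $J$, hence on its forward images, hence on $J$. This
contradiction proves the claim.

Let $y_i$ be the first point of the orbit of $x_i$ in $V_{\tau,A}$. There is a
critical point $\omega$ with $\dist(y_i,\omega)\le Ar_\tau(\omega)$ and
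$r_\tau(\omega)\le(A+1)r_\tau(y_i)$. Suppose that $k$ exceeds a suitable number $N$,
depending only on $d$, $A$ and $\theta$. Then for every $\tau$ there are $i\ne j$ with
$\dist(y_i,y_j)\le\theta r_\tau(y_i)/100$. Put
$B=B(y_i,\theta r_\tau(y_i)/10)$. By Theorem~\ref{t:koebe}, the branches leading back
to $x_i$ and to $x_j$ are both univalent on the concentric disc eight times larger,
and their images are as small as we like when $\tau$ is large. So (D) and
\eqref{e:transfer} give both $m_j(B)<m_i(B)$ and $m_i(B)<m_j(B)$, which is absurd.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
Here $J_\eta=J$ for some $\eta$. Take $N$ from Theorem~\ref{t:finite}.

(a). Let $m$ be a difference of $\delta$-conformal measures. The formula
$m^+(E)=\sup_{E'\subset E}m(E')$ shows that its positive part is
$\delta$-conformal. So these differences form a vector lattice of measures, with no
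$N+1$ pairwise singular non-zero elements. Such a lattice has dimension at most $N$.

(b). The restriction of area to a completely invariant subset of $J$ is
$2$-conformal. So at most $N$ such sets of positive area can be pairwise disjoint.

(c). For each open set $U$ of a countable basis, the set
$\{x:\omega(x)\cap U\ne\emptyset\}$ is completely invariant. Hence $\omega(x)$ is almost
everywhere constant on each component. Let $\Lambda_\tau$ be the set of points of
$J$ whose orbits avoid $V_{\tau,A}$. It is forward invariant. If it had a Lebesgue
density point, the branches $G_n$ of the previous proof would show that it has full
area in some disc. Then $J=\Chat$, the disc eventually covers the sphere, and
$\Lambda_\tau$ has full area. This is impossible, because $V_{\tau,A}$ has interior.
So almost every orbit in $J$ meets $V_{\tau,A}$ for all integers $\tau\ge3$. As
$r_\tau\to0$ on $J$, such an orbit accumulates on $\Crit$, unless it is one of the
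countably many which hit $\Crit$.

(d). By (b), at most $N$ physical measures have a basin meeting $J$ in positive
area. In the Fatou set, an orbit either converges to one of finitely many cycles or
equidistributes on an invariant curve of a rotation domain. The preimages of such
a curve have zero area.
\end{proof}

\subsection{Proof of Theorem~\ref{t:koebe}}

Fix $\tau\ge3$, and write $r=r_\tau$ and $B_z=B(z,r(z)/20)$. We identify a conformal
metric with its density with respect to the spherical metric. The proof rests on
the following proposition, which is valid for every rational map.

\begin{prop}\label{p:metric}
There are constants $C_0\ge2$ and $0<t_0<1$, depending only on $f$, a continuous
conformal metric $\rho=\rho_\tau$, and continuous functions
$\alpha:\Chat\to[0,\infty)$ and $\beta:\Chat\to[0,\infty]$, such that
$\log|Df|_\rho=\alpha-\beta$ and:
\begin{enumerate}
\item[(a)] $1/C_0\le\rho\, r\le C_0$ everywhere.
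\item[(b)] If $y\in B_z$ then $\alpha(y)\ge\alpha(z)/C_0$. If moreover
$\beta(z)\le t_0$, then $\beta(z)/C_0\le\beta(y)\le C_0\beta(z)$.
\item[(c)] For $0<t<t_0$,
$$\int_{\{\beta<t\}}\beta\, r^{-2}\,dA\le\frac{C_0}{\log(t_0/t)}.$$
\item[(d)] For $0<t<t_0$ there is $A$, independent of $\tau$, such that
$\{\beta\ge t\}\subset V_{\tau,A}$.
\end{enumerate}
\end{prop}

We postpone its proof and first derive the theorem. Put $\kappa=1/(2C_0^2)$ and
$\theta=1/(400C_0^2)$. Let $t<t_0/C_0$ be a small number, to be chosen depending only
on $f$ and $\eta$. Call an orbit $z_0,\dots,z_n$ in $J$ \emph{admissible} if
$z_k\notin Z_\eta$ and $\beta(z_k)<t$ for $0\le k<n$. By (d) it suffices to prove that
every admissible orbit satisfies:
\begin{enumerate}
\item[(A1)] $\sum_{k<n}\beta(z_k)\le\kappa\bigl(1+\sum_{k<n}\alpha(z_k)\bigr)$;
\item[(A2)] $|Df^n(z_0)|_\rho\ge1/2$, and the branch taking $z_n$ to $z_0$ extends
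to a univalent map $B(z_n,\theta r(z_n))\to B_{z_0}$.
\end{enumerate}
Both are trivial for $n=0$. The next two lemmas give the induction on the
length $n$.

\begin{lemma}
If (A1) holds for all admissible orbits of length at most $n$, then (A2) holds for
those of length $n$.
\end{lemma}

\begin{proof}
By (b), $\beta$ is finite on $B_{z_k}$ for $k<n$, so these discs contain no critical
point. Let $w_0,\dots,w_n$ be an orbit with $w_k\in B_{z_k}$ for all $k<n$. By (b), and
(A1) applied to $z_k,\dots,z_n$,
$$
\log|Df^{n-k}(w_k)|_\rho\ \ge\ \frac1{C_0}\sum_{j=k}^{n-1}\alpha(z_j)
-C_0\sum_{j=k}^{n-1}\beta(z_j)\ \ge\ -C_0\kappa\ >\ -\log2 .
$$
A radius of $B(z_n,\theta r(z_n))$ has $\rho$-length at most $2C_0\theta$, by (a). Lift it
by $f^{n-k}$ starting from $z_k$, for all $k<n$ at once. As long as all the lifts remain
in the discs $B_{z_k}$, they have $\rho$-length at most $4C_0\theta$, and so spherical
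length at most $8C_0^2\theta r(z_k)=r(z_k)/50$. Hence they never leave these discs.
The branch therefore continues along every radius. Being an inverse branch, it is
univalent.
\end{proof}

\begin{lemma}
Let $t$ be small enough, depending only on $f$ and $\eta$. If (A2) holds for all
admissible orbits of length less than $n$, then (A1) holds for those of length $n$.
\end{lemma}

\begin{proof}
Cut $\{0,\dots,n-1\}$ into consecutive blocks, ending a block as soon as the sum of
$\alpha(z_k)$ over it exceeds $1$. There are at most $1+\sum_{k<n}\alpha(z_k)$ blocks. So it
is enough to show that $\sum_{k\in I}\beta(z_k)\le\kappa$ for each block $I$.

Let $l=\max I<n$. For $k\in I$, (A2) gives a branch
$G_k:B(z_l,\theta r(z_l))\to B_{z_k}$ of $f^{-(l-k)}$. Since $\beta\ge0$ and
$\sum_{j=k}^{l-1}\alpha(z_j)\le1$, we have $|DG_k(z_l)|_\rho\ge1/e$.

We claim that no point $y$ lies in more than $N_0$ of the discs $B_{z_k}$, $k\in I$,
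where $N_0$ depends only on $f$ and $\eta$. Rescale the common domain of the $G_k$ to the
unit disc, and rescale a chart at $y$ by the factor $1/r(y)$. The maps $G_k$ with
$y\in B_{z_k}$ become univalent self-maps of the unit disc, with $|G_k'(0)|\ge c$ by (a).
If there are more than $N_0$ of them, then by Montel's theorem there are $i<j$ with
$|G_i-G_j|\le c\eta/20$ on $\{|\zeta|\le1/2\}$. The image of this disc under $G_i$ contains
the disc of radius $c/8$ about $G_i(0)$, and $f^{j-i}\circ G_i=G_j$. Thus
$z_i\in Z_\eta$, contrary to admissibility. This proves the claim.

By (b), on $B_{z_k}$ we have $\beta(z_k)/C_0\le\beta<C_0t$. So by the claim and (c),
$$
\sum_{k\in I}\beta(z_k)\le C\sum_{k\in I}\int_{B_{z_k}}\beta\, r^{-2}\,dA
\le\frac{CN_0}{\log(t_0/(C_0t))}.
$$
This is at most $\kappa$ when $t$ is small.
\end{proof}

\subsection{Construction and geometry of the metrics}\label{s:metrics}

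Here we prove Proposition~\ref{p:metric}. Fix $\delta_0\le1/10$ with
$2\delta_0\max|Df|<1$; this is the constant of Theorem~\ref{t:margulis}.
If $\Gamma$ is a continuum of diameter at most $\delta_0$, its \emph{filling} $\widehat\Gamma$ is
the complement of that component of $\Chat\setminus\Gamma$ which contains a hemisphere.

\begin{lemma}\label{l:fill}
If $\diam f^j(\Gamma)\le\delta_0$ for $0\le j\le n$ and $y\in\Gamma$, then
$f^n(\widehat\Gamma)\subset\overline{B(f^n(y),\delta_0)}$.
\end{lemma}

\begin{proof}
This is clear for $n=0$. If it holds for $n-1$, then $f^n(\widehat\Gamma)$ has diameter less
than $1$. Its boundary lies in $f^n(\Gamma)$, hence in the closed disc. The complement
of that disc is connected and has diameter $\pi/2$, so it misses $f^n(\widehat\Gamma)$.
\end{proof}

\begin{lemma}\label{l:reverse}
There are $L\ge2$ and $r_0>0$ such that $\mu(B(z,Ls))\ge2\mu(B(z,s))$ whenever
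$z\in\Chat$ and $Ls\le r_0$. Consequently, for $s\le r_0$,
\begin{equation}\label{e:pot}
\int_{B(z,s)}\log\frac{s}{\dist(y,z)}\,d\mu(y)\le C\mu(B(z,s)).
\end{equation}
\end{lemma}

\begin{proof}
Take $r_0=\delta_0/2$ and $L$ large, and suppose the first inequality fails. Choose
$n\ge0$ with $1\le d^n\mu(B(z,s))<d$. Cut $B(z,Ls)\setminus B(z,s)$ into $2d$ round annuli of
equal modulus. One of them, $R$, has $d^n\mu(R)<1/2$. So $\mu(f^j(R))<1/2$ for
$0\le j\le n$. As $\mu$ has no atoms, each $f^j(R)$ omits three points at mutual
distance at least $c$. By the Schwarz--Pick lemma, the core circle $\Gamma$ of $R$ satisfies
$\diam f^j(\Gamma)\le C/\log L\le\delta_0$.

By Lemma~\ref{l:fill}, $f^n(\widehat\Gamma)$ lies in a closed disc of radius $\delta_0$. On that
disc $\mu$ has a potential $p$ with $|p|\le C$. Then $p\circ f^n$ is a potential of
$d^n\mu$ on $\widehat\Gamma$, and Jensen's formula gives
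$$
d^n\mu(B(z,s))\,\frac{\log L}{4d}\le2C .
$$
This is false for $L$ large. Finally, \eqref{e:pot} follows by summing over the discs
$B(z,L^{-j}s)$.
\end{proof}

We fix $r_1<\frac12\diam J$ with $2L^5r_1\le r_0$. In the equations below, metrics are
written through their Euclidean densities in a chart, and $\Delta$ is the distributional
Laplacian. On a disc of radius at most $r_0$ about the center of a chart, spherical and
Euclidean lengths agree within one percent.

For $\tau\ge3$ let $\rho_\tau$ be a positive continuous conformal metric on $\Chat$ with
\begin{equation}\label{e:liouville}
\Delta\log\rho_\tau=\rho_\tau^2-2\pi\tau\mu .
\end{equation}
To see that it exists, let $\sigma=1/(1+|\zeta|^2)$, and let $p$ be a continuous function
on $\Chat$ with $\Delta p=2\pi\mu-2\sigma^2$. For $\rho_\tau=e^{\phi-\tau p}\sigma$ the equation reads
$\Delta\phi=(e^{-2\tau p}e^{2\phi}-2\tau+4)\sigma^2$. Very negative constants are subsolutions and
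very positive constants are supersolutions, so monotone iteration gives a continuous
solution \cite{KW}.

We shall use the usual comparison argument. If $\Delta\phi_1\ge e^{2\phi_1}-m$ and
$\Delta\phi_2=e^{2\phi_2}-m$ for a measure $m$, and $e^{\phi_1}$ and $\phi_2$ are continuous, then
$\phi_1-\phi_2$ is strictly subharmonic where it is positive. So it has no positive local
maximum.

Put $\rho=\rho_\tau$ and $\whrho=\rho_{d\tau}$. Let $\mathcal R$ be the sum of the unit masses at the
$2d-2$ critical points, counted with multiplicity. Since $f^*\mu=d\cdot\mu$,
$$
\Delta\log f^*\rho=(f^*\rho)^2-2\pi d\tau\mu+2\pi\mathcal R .
$$
By comparison, $\rho_3\le\rho\le\whrho$ and $f^*\rho\le\whrho$. We define
$$
\alpha=\log(\whrho/\rho),\qquad\beta=\log(\whrho/f^*\rho).
$$
These functions are non-negative, $\log|Df|_\rho=\alpha-\beta$, and
\begin{equation}\label{e:ab}
\Delta\alpha=(1-e^{-2\alpha})\whrho^{\,2}-2\pi(d-1)\tau\mu,\qquad
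\Delta\beta=(1-e^{-2\beta})\whrho^{\,2}-2\pi\mathcal R .
\end{equation}
In particular the measure $\nu$ with density $(1-e^{-2\beta})\whrho^{\,2}$ has total mass
$2\pi(2d-2)$, whatever $\tau$ is.

\begin{lemma}\label{l:size}
For every $z$ we have $c/r(z)\le\rho(z)\le\whrho(z)\le C/r(z)$.
\end{lemma}

\begin{proof}
Use a chart at $z$, rescaled by $1/r(z)$. For the upper bound put
$$
P(\zeta)=d\tau\int_{|y|<1}\log\frac2{|\zeta-y|}\,d\mu(y).
$$
On the unit disc $P$ is continuous and non-negative, and $P(0)\le C$ by \eqref{e:pot}.
The function $\phi=\log\whrho-P$ satisfies $\Delta\phi\ge e^{2\phi}$ there. Comparison with the
hyperbolic metric of the disc gives $\whrho(0)\le2e^{P(0)}$.

For the lower bound we may assume $r(z)<r_1$, since $\rho\ge\rho_3$. Then
$\tau\mu(B(z,2r(z)))>1$. By Lemma~\ref{l:reverse}, each of the three annuli
$$
B(z,2L^{j+1}r(z))\setminus B(z,2L^jr(z)),\qquad j=0,2,4,
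$$
carries a measure $m_j\le\tau\mu$ of mass $4/5$. In our chart these annuli lie in a disc of
radius $C$, at distance at least $1$ from each other and from $0$. Put
$$
U(\zeta)=\sum_j\int\log|\zeta-y|\,dm_j(y),\qquad h(\zeta)=e^{-2U(\zeta)}(1+|\zeta|)^{4/5}.
$$
These functions are continuous, because $m_j\le\tau\mu$. By Jensen's inequality the factor of
$e^{-2U}$ coming from $m_j$ is at most $\frac54\int|\zeta-y|^{-8/5}dm_j(y)$. Near one annulus
the other two factors are bounded. Also $h\le C|\zeta|^{-4}$ for $|\zeta|\ge C$, and
$c\le h\le C$ for $|\zeta|\le1/2$. Hence, integrating with respect to Euclidean area,
$\int h\ge c$ and $\int h\log(2+|\zeta|)\le C$. The function
$$
\psi(\zeta)=\frac25\cdot\frac{\int h(y)\log|\zeta-y|}{\int h(y)}
$$
therefore satisfies $\psi(0)\ge-C$ and $\psi\le\frac25\log(1+|\zeta|)+C$. Moreover
$\Delta\psi\ge ch\ge c_1^2e^{2\psi-2U}$, for some $c_1>0$ depending only on $f$. So
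$\phi=\psi-U+\log c_1$ satisfies $\Delta\phi\ge e^{2\phi}-2\pi\tau\mu$. At infinity
$\phi\le-2\log|\zeta|+O(1)$ and $\log\rho=-2\log|\zeta|+O(1)$. Thus $(\phi-\log\rho)^+$ is a bounded
subharmonic function on $\C$. It is constant, and by comparison it is zero. This gives
$\rho(0)\ge e^{\phi(0)}\ge c$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:metric}]
(a). This is Lemma~\ref{l:size}.

(b). Let $(u,m)$ be $(\alpha,(d-1)\tau\mu)$ or $(\beta,\mathcal R)$. Assume $u(z)<\infty$ and write
$r=r(z)$. By \eqref{e:ab} and Lemma~\ref{l:size}, on $B(z,r/2)$ we have
$$
-2\pi m\le\Delta u\le Cr^{-2}u-2\pi m .
$$
Let $\bar u(s)$ be the mean of $u$ on the circle $|\zeta|=s\le r/2$ in a chart at $z$.
Jensen's formula and the right inequality give
$$
\bar u(s)+\int_0^s m(\{|\zeta|<x\})\frac{dx}x\le u(z)+\frac Cr\int_0^s\bar u(x)\,dx .
$$
By Gronwall's lemma the right side is at most $Cu(z)$. Hence
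\begin{equation}\label{e:weak}
r^{-2}\int_{B(z,r/3)}u\,dA+m(B(z,r/3))\le Cu(z).
\end{equation}
In particular, if $\beta(z)$ is smaller than a suitable constant then $B(z,r/3)$ contains no
critical point. Assume this when $u=\beta$.

Let $y\in B(z,r/15)$, so that $B(y,r/4)\subset B(z,r/3)$. Since $\Delta u\geq-2\pi m$,
$$
u(y)\le Cr^{-2}\int_{B(y,r/4)}u\,dA+C\int_{B(y,r/4)}\log\frac{r/4}{\dist(x,y)}\,dm(x).
$$
The last term is at most $Cm(B(y,r/4))$ for $u=\alpha$, by \eqref{e:pot}, and it is zero for
$u=\beta$. So $u(y)\le Cu(z)$ by \eqref{e:weak}. If $y\in B_z$ then $z\in B(y,r(y)/15)$, and
the roles of $y$ and $z$ may be exchanged, provided $t_0$ is small. This proves (b).

(c). If $\beta(z)\le t_0$ then $\beta+r^2|\Delta\beta|\le C\beta(z)$ on $B_z$. The interior gradient
estimate for Poisson's equation gives $|\nabla\beta(z)|\le C\beta(z)/r(z)$. Let $\chi$ be equal to
$1$ where $\beta\le t$, to $0$ where $\beta\ge t_0$, and to $\log(t_0/\beta)/\log(t_0/t)$ in between.
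It is Lipschitz and vanishes near $\Crit$. Integrating by parts,
\begin{align*}
\nu(\{\beta<t\})\le\int\chi\,\Delta\beta
&=\frac1{\log(t_0/t)}\int_{\{t<\beta<t_0\}}\frac{|\nabla\beta|^2}{\beta}\,dA\\
&\le\frac C{\log(t_0/t)}\int_{\{\beta<t_0\}}\beta\, r^{-2}\,dA .
\end{align*}
On $\{\beta<t_0\}$ the measures $\nu$ and $\beta r^{-2}dA$ are comparable. Since $\nu$ has mass
$2\pi(2d-2)$, (c) follows.

(d). If $\beta(z)\ge t$, then (b) gives $\beta\ge t/C_0$ on $B(z,r(z)/25)$. So this disc has
$\nu$-measure at least $ct$. A maximal disjoint family of such discs has at most $C/t$
members. If $z_i$ are their centers, the discs $B(z_i,r(z_i)/10)$ cover $\{\beta\ge t\}$.
Every component of their union contains a critical point. Indeed, otherwise $\beta$
would be subharmonic on it, less than $t$ on its boundary, and at least $t$ at some
$z_i$. So each point of $\{\beta\ge t\}$ is joined to a critical point by a chain of at most
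$C/t$ of these discs. On each disc $r$ varies by a factor at most $11/9$, and (d) follows.
\end{proof}

\section{Iterates close to the identity}\label{s:margulis}

In this section we prove Theorem~\ref{t:margulis}. After rescaling, an iterate which
is close to the identity looks like a translation. We shall follow many parallel
strips backwards under it. A strip which comes back, or which goes on forever, yields
(1) or (2). An area estimate shows that the strips cannot all be stopped by critical
values.

Throughout, we assume that $f$ is not locally discrete and that (1) and (2) both fail
for some $\eps>0$, and we seek a contradiction. If $f$ is a polynomial we only assume
that (1) fails. We may take $\eps<\delta_0$. The failure of (1) implies that
\begin{equation}\label{e:nofix}
\text{no iterate $g$ of $f$ has a fixed point $p$ with $|g'(p)-1|<\eps$.}
\end{equation}

\subsection{Almost translations}

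Take a sequence $\eta\to0$, with points $z\in Z_\eta$ and corresponding iterates $g=f^q$.
Limits and the symbol $o(1)$ refer to this sequence, and we pass to subsequences freely.
By Cauchy's estimate, $g'\to1$ uniformly on the concentric discs of half the radius. So
$g(z)\ne z$ by \eqref{e:nofix}. Multiply a chart at $z$ by a constant so that $g(0)=1$. In
this coordinate
\begin{equation}\label{e:trans}
g(\zeta)\to\zeta+1\quad\text{locally uniformly on }\C ,
\end{equation}
and bounded sets have spherical diameter tending to $0$. For each fixed $j$ the map $g^j$
is eventually univalent on any given disc, and hence so are all $f^k$ with $0\le k\le jq$.

We record a remark. Suppose that maps $h$ are meromorphic and univalent on discs
exhausting $\C$, commute with $g$, and take bounded values at some bounded points $w$. Then
\emph{a subsequence converges to a translation}. Indeed, the relations
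$h(g^j(w))=g^j(h(w))$, $j=0,1,2$, normalize $h$ at three points. So a subsequence converges
to a M\"obius map, which commutes with $\zeta+1$.

Choose $1\le k\le q$ minimizing $|f^k(0)|$. By the remark $f^k$ tends to a translation, so
$0<|f^k(0)|\le1$ by \eqref{e:nofix}. Replace $g$ by $f^k$ and rescale again. Then
\eqref{e:trans} still holds, and in addition
\begin{equation}\label{e:closest}
|f^k(0)|\ge1\qquad\text{for }0<k<q .
\end{equation}

We use three large constants, chosen in this order before letting $\eta\to0$: a number
$W\in\Z+\frac12$, an integer $M$, and an integer $T\ge100MW$. For $1\le a\le M$ put
$z_a=3aW\sqrt{-1}$, and let
$$
D_a=\{|\zeta-z_a|<W\},\qquad D_a'=\{|\zeta-z_a|<W/2\},\qquad\Omega=\{|\zeta|<2T\}.
$$
For $|k|\le10Tq$ define $F_k=f^{k+10Tq}\circ g^{-10T}$, where $g^{-1}$ is the branch close to
$\zeta-1$. These maps are univalent on discs exhausting $\C$. We have $F_k=f^k$ for $k\ge0$, and
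\begin{equation}\label{e:equiv}
f\circ F_k=F_{k+1},\qquad g\circ F_k=F_{k+q}=F_k\circ g .
\end{equation}

On each $D_a$ we continue the sequence backwards. Suppose that $F_{k+1}$ is defined and
that $F_{k+1}(D_a)$ contains no critical value of $f$. Let $F_k$ be the branch of
$f^{-1}\circ F_{k+1}$ on $D_a$ which agrees with $F_{k+q}\circ g^{-1}$ on the connected set
$D_a\cap g(D_a)$. It is univalent, and \eqref{e:equiv} holds wherever both sides are
defined. In this way $F_k$ is defined on $D_a$ for $-n_a\le k\le10Tq$, where
$10Tq\le n_a\le\infty$. If $n_a$ is finite, then $F_{-n_a}(D_a)$ contains a critical value.

\begin{lemma}\label{l:affine}
Let $F=F_k$ be defined on the disc of radius $R\ge W/3$ about a point $\zeta$ with
$|\zeta|\le 3T$, and put $y=F(\zeta)$. Then $\dist(g(y),y)\le C/R$. In a chart at any point within
distance $\delta_0$ of $y$, we have $F'=F'(\zeta)(1+O(1/R))$ on the disc of radius $3$ about
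$\zeta$, and
$$
g(y)-y=F'(\zeta)\bigl(1+O(1/R)+o(1)\bigr),\qquad g'(y)=1+O(1/R)+o(1).
$$
The errors are uniform in $k$. For a polynomial the same estimates hold in the
coordinate of its dynamical plane.
\end{lemma}

\begin{proof}
Fix two cycles of $f$ of period at least $3$. Some iterate of $f$ takes the image of $F$ into
a small neighborhood of $z$, which misses one of them. So $F$ omits that cycle. By the
Schwarz--Pick lemma its spherical derivative is at most $C/R$ on the disc of radius $R/2$.
Hence $F$ is holomorphic, in the given chart, on the disc of radius $cR$. Now apply Koebe's
theorem, \eqref{e:trans} and $g\circ F=F\circ g$. For a polynomial, $F$ omits $\infty$ and Koebe's
theorem applies directly.
\end{proof}

We fix $W$ so large that these errors are less than $\eps/2$ for $R=W/3$.

\subsection{Proof of Theorem~\ref{t:margulis}}

We first show that the strips do not come back.

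\begin{lemma}\label{l:return}
Let $w\in D_a'$ and $-n_a\le k\le Tq$. If $F_k(w)\in\Omega$, then $k=jq$ for an integer $j$ with
$|j|\le10T$. In particular $F_k(w)=w+j+o(1)$.
\end{lemma}

\begin{proof}
Suppose not. We choose an integer $l\ge1$, a point $y$, a path $\gamma_1$ from $y$ to $f^q(y)$,
and a path $\gamma_2$ from $y$ to $f^l(y)$.

{\em Case 1.} Assume $k<-10Tq$. Take $l=-k$, $y=F_k(w)$, $\gamma_1=F_k([w,g(w)])$ and
$\gamma_2=[y,w]$.

{\em Case 2.} Assume $|k|\le10Tq$, and let $0<l<q$ be the remainder of $k$ modulo $q$. By the
remark above $F_k$ tends to a translation. Hence so does $f^l$, say to $\zeta+b$. Take $y=0$,
$\gamma_1=[0,1]$ and $\gamma_2=[0,f^l(0)]$.

In both cases the chain
$$
\Gamma=\sum_{j=0}^{l-1}f^j(\gamma_1)-\sum_{j=0}^{q-1}f^j(\gamma_2)
$$
has zero boundary. Let $\Gamma^+$ be the union of the supports of $f^j(\Gamma)$, $0\le j\le q$. By
Lemma~\ref{l:affine}, $g$ moves the points of $\Gamma^+$ by less than $\eps$. Since (2) fails,
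every component of $\Gamma^+$ has diameter less than $\delta_0$.

Let $\Gamma_0$ be a component of the support of $\Gamma$, and use a chart at one of its points.
By Lemma~\ref{l:fill}, $g$ is holomorphic in this chart near $\widehat\Gamma_0$. By
Lemma~\ref{l:affine} and the maximum principle, $|g'-1|<\eps$ on $\widehat\Gamma_0$. By
\eqref{e:nofix}, $g$ has no fixed point there. So the integral of $d\xi/(g(\xi)-\xi)$ over the
part of $\Gamma$ in $\Gamma_0$ is zero. For a polynomial the same conclusion holds in the
coordinate of the dynamical plane, whatever the size of $\Gamma_0$, because $g$ has no poles.
This is the only place where (2) is used.

Let $I=0$ be the sum of these integrals over all the components. We compute it arc by arc,
using Lemma~\ref{l:affine}. In Case~1 each $f^j(\gamma_1)$ contributes a number with real part at
least $1/2$, and each $f^j(\gamma_2)$ contributes $w-y+o(1)$. So
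$|I|\ge l/2-q(4T+1)>0$, a contradiction.

In Case~2 the maps involved are univalent on discs exhausting $\C$, so
$I/q=l/q-b+o(1)$. Hence $b\in[0,1]$. But $f^l(0)\to b$ and $f^{q-l}(0)\to1-b$, which
contradicts \eqref{e:closest}.
\end{proof}

Suppose that $F_k(w)=F_l(w')$, with $w\in D'_a$, $w'\in D'_{a'}$ and $k\le l\le Tq$. Applying
$f^{Tq-l}$ gives $F_{k-l+Tq}(w)=g^T(w')\in\Omega$. So by Lemma~\ref{l:return},
\begin{equation}\label{e:overlap}
a=a',\qquad (k-l)/q\in\Z,\qquad w'=w+(k-l)/q+o(1).
\end{equation}
Put $b_a=z_a+1/2$. By \eqref{e:overlap} the sets
$$
U_{a,k}=F_k(\{|\zeta-b_a|<1/10\}),\qquad1\le a\le M,\quad-n_a\le k\le0,
$$
are pairwise disjoint. The remaining ingredient is the following lemma, which we prove in
Section~\ref{s:last}.

\begin{lemma}\label{l:survive}
If $M$ and then $T$ are chosen large enough, and $\eta$ is small, then $n_a=\infty$ for some $a$.
\end{lemma}

\begin{proof}[Completion of the proof of Theorem~\ref{t:margulis}]
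Fix such $\eta$ and $a$. The areas of the disjoint sets $U_{a,k}$ tend to $0$ as $k\to-\infty$. By
Lemma~\ref{l:affine}, the points $y_k=F_k(b_a)$ then satisfy $\dist(g(y_k),y_k)\to0$. Any
accumulation point $p$ of this sequence is fixed by $g$, and $|g'(p)-1|\le\eps/2$ by the same
lemma. This contradicts \eqref{e:nofix}.
\end{proof}

\subsection{Proof of Lemma~\ref{l:survive}}\label{s:last}

Suppose that all the $n_a$ are finite. Let $S$ be the set of critical values of $f$, and put
$$
X=\{F_k(z_a):\ 1\le a\le M,\ -n_a\le k<Tq\},\qquad E=\{g^T(z_a):\ 1\le a\le M\},
$$
and $Y=X\cup E\cup S$. Write $\lambda_X$ for the hyperbolic metric of curvature $-1$ on
$\Chat\setminus X$, and similarly for other finite sets. Let $u=\log(\lambda_Y/\lambda_X)\ge0$. Since
$f(X)\subset Y$ and $f$ is a covering over $\Chat\setminus Y$,
\begin{equation}\label{e:pull}
\lambda_X\le f^*\lambda_Y=e^{u\circ f}f^*\lambda_X\qquad\text{on }\Chat\setminus f^{-1}(Y).
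\end{equation}

\medskip
{\em Step 1: a Harnack inequality.} For each $R$ there is $C_R\geq1$, depending only on $R$,
with the following property. If $u(y)\le1/C_R$, then the closed $\lambda_X$-ball of radius $R$ about
$y$ misses $Y$, and $u\le C_Ru(y)$ on it.

To see this, lift to the universal covering disc of $\Chat\setminus X$. If a lift of a point of
$Y$ lies within distance $R+2$ of the lift of $y$, then comparison with the once punctured disc
bounds $u(y)$ from below in terms of $R$. Otherwise, comparison with the ball of radius $R+2$
bounds $u$ from above on the ball of radius $R+1$. There $u$ solves
$\Delta u=(e^{2u}-1)\lambda_X^2$, which we regard as a linear equation $\Delta u=hu$ with $h$ bounded.
The usual Harnack inequality applies.

\medskip
{\em Step 2: the area estimate.} Let $Q=\{|\zeta-T|<T/2\}$. We claim that, for $T$ large
depending on $M$ and $W$,
\begin{equation}\label{e:area}
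\int_{\Chat\setminus Q}(\lambda_Y^2-\lambda_X^2)\le2\pi(2d-2)+1 .
\end{equation}
By Gauss--Bonnet, $\int(\lambda_Y^2-\lambda_{X\cup E}^2)\le2\pi(2d-2)$. For the contribution of $E$ we
adapt the argument of \cite[Lemma~4.1]{Y}. The disc $\{|\zeta-T|<4MW\}$ contains $E$ and the
three points $g^{T-j}(z_1)\in X$, $j=1,2,3$. Let $Q'$ be the exterior, in the sphere, of the
circle $|\zeta-T|=5MW$. Comparison with the sphere punctured at these three points shows that
the $\lambda_X$-distance from $Q'$ to $E$ is bounded below in terms of $M$ and $W$. By the
Schwarz--Pick lemma, $u_0=\log(\lambda_{X\cup E}/\lambda_X)$ satisfies $0\le u_0\le C(M,W)$ on $Q'$.
Off $X$ we have $\Delta u_0=\lambda_{X\cup E}^2-\lambda_X^2\ge0$, so $u_0$ extends subharmonically to $Q'$.
Jensen's formula on the disc $Q'$ gives
$$
\int_{\Chat\setminus Q}(\lambda_{X\cup E}^2-\lambda_X^2)\le\frac{2\pi C(M,W)}{\log(T/(10MW))},
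$$
and \eqref{e:area} follows.

\medskip
{\em Step 3: choice of a strip.} By Lemma~\ref{l:return} the sets $U_{a,k}$ miss $Q$. By
\eqref{e:overlap}, $F_k(\{|\zeta-b_a|<1/4\})$ misses $X$. So $U_{a,k}$ lies within
$\lambda_X$-distance $1$ of $F_k(b_a)$. By Step~1, $u\ge c\min(u(F_k(b_a)),1)$ on $U_{a,k}$. The set
$X$ contains the three points $F_k(g^j(z_a))$, $j=0,1,2$, and $F_k$ is almost affine near
$z_a$ by Lemma~\ref{l:affine}. Hence $U_{a,k}$ has $\lambda_X$-area at least $c$. As these sets are
disjoint, \eqref{e:area} gives
$$
\sum_{a=1}^M\ \sum_{k=-n_a}^0\min\bigl(u(F_k(b_a)),1\bigr)\le C ,
$$
with $C$ independent of $M$ and $T$.

The strips $\Sigma_a=\bigcup_{k=-n_a}^0F_k(D_a')$ are pairwise disjoint, by \eqref{e:overlap}. So at
most $2d(W+1)$ of them meet the set $S'=\bigcup_{0\le j<W}g^j(S)$. Put $R=100W$. If $M$ is large
in terms of $W$, we can therefore choose $a$ with
\begin{equation}\label{e:good}
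\Sigma_a\cap S'=\emptyset\qquad\text{and}\qquad\sum_{k=-n_a}^0u(F_k(b_a))\le\frac1{2C_R}.
\end{equation}

\medskip
{\em Step 4: this strip is not stopped.} Write $n=n_a$. There is $w\in D_a$ such that
$v=F_{-n}(w)$ belongs to $S$.

Assume first that $|w-z_a-j|<1/10$ for some integer $j$. Then $|j|<W$ and $w'=g^{-j}(w)$ lies in
$D_a'$. The points of the $g$-orbit between $w$ and $w'$ lie in $D_a$, so \eqref{e:equiv} applies.
If $j\ge0$ we get $v=F_{-n+jq}(w')\in\Sigma_a$. If $j<0$ we get $g^{|j|}(v)=F_{-n}(w')\in\Sigma_a$.
Both contradict \eqref{e:good}.

So $w$ is at distance at least $1/10$ from $z_a+\Z$. Join $b_a$ to $w$ by a path $\gamma\subset D_a$ of
Euclidean length at most $2W$ which keeps this distance from $z_a+\Z$. By Lemma~\ref{l:return},
$X\cap\Omega$ lies within $o(1)$ of $\bigcup_{a'}(z_{a'}+\Z)$. Hence $\lambda_X\le25$ on $\gamma$, and $\gamma$ has
$\lambda_X$-length at most $R/2$.

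We show, by descending induction from $k=0$ to $k=-n$, that $F_k(\gamma)$ misses $X$ and has
$\lambda_X$-length at most
$$
\frac R2\exp\Bigl(C_R\sum_{k<l\le0}u(F_l(b_a))\Bigr).
$$
By \eqref{e:good} this number is less than $R$. So if the statement holds for $k$, then Step~1
shows that $F_k(\gamma)$ misses $Y$ and that $u\le C_Ru(F_k(b_a))$ along it. Then \eqref{e:pull}
gives the statement for $k-1$. For $k=-n$ we conclude that $F_{-n}(\gamma)$ misses $Y$. But it ends
at $v\in S\subset Y$. This contradiction proves the lemma. \qed

\end{document}
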